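\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ddc}{dd^c}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}

\title[Equilibrium states of meromorphic self-maps]{Equilibrium states of
meromorphic self-maps with a dominant topological degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

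\begin{document}

\begin{abstract}
Let $f$ be a dominant meromorphic self-map of a compact complex manifold of
dimension $k$, with $d_k>d_{k-1}$. We show that the transfer operator of every
H\"older weight of oscillation less than $\log(d_k/d_{k-1})$ has a spectral gap.
Nothing is assumed about the indeterminacy set or the critical set. The pressure
is real analytic, and the associated invariant measure satisfies the Berry--Esseen
and local limit theorems. On a K\"ahler manifold this measure is the unique
equilibrium state, and the bound on the oscillation is optimal. The main tool is a
Banach lattice of functions dominated by squares of Sobolev test functions.
\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 37F80, 37D35, 32H50, 32U40, 60F05.

\section{Introduction}

Throughout, $X$ is a connected compact complex manifold of dimension $k$ and $f$ is
a dominant meromorphic self-map of $X$, with indeterminacy set $I$. Choose a
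Hermitian metric $\omega$ for which $\mu_0:=\omega^k$ has mass one. The dynamical
degrees are
$$d_q:=\limsup_{n\to\infty}\Big(\int_X (f^n)^*\omega^q\wedge\omega^{k-q}\Big)^{1/n},$$
and $d_k$ is the number of preimages of a generic point. For a real continuous
function $\phi$ on $X$, called a \emph{weight}, put
$S_n\phi:=\phi+\dots+\phi\circ f^{n-1}$ and
$$\cL_\phi F(y):=\sum_{f(x)=y}e^{\phi(x)}F(x),\qquad
P(\phi):=\limsup_{n\to\infty}\frac1n\log\int_X\cL_\phi^n1\,d\mu_0 .$$
The first formula makes sense for generic $y$. The \emph{pressure} $P(\phi)$ does
not depend on $\omega$. We say that $\phi$ is \emph{admissible} if it is H\"older
continuous and
$$P(\phi)>\max\phi+\log d_{k-1}.$$
Since $\min\phi\le P(\phi)-\log d_k\le\max\phi$, such weights exist exactly when
$d_k>d_{k-1}$. In that case every H\"older weight with
\begin{equation}\label{eq-osc}
\max\phi-\min\phi<\log(d_k/d_{k-1})
\end{equation}
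is admissible.

Our aim is to build the thermodynamic formalism of these maps. We write
$\nu(F):=\int F\,d\nu$, and $\cC^\gamma$ is the space of H\"older functions of
exponent $0<\gamma\le1$.

\begin{theorem}\label{th-gap}
Let $\phi\in\cC^\gamma$ be admissible and $\lambda:=e^{P(\phi)}$. There are a
probability measure $m$ without mass on pluripolar sets, a Banach space $\cB$ of
functions on $X$, a function $h\in\cB$ and constants $C>0$, $0<\theta<1$ such
that:

$(i)$ $\cB$ contains $\cC^\gamma$, multiplication
$\cC^\gamma\times\cB\to\cB$ is bounded, and the norm of $\cB$ dominates the norms
of $L^1(\mu_0)$ and $L^1(m)$;

$(ii)$ $h>0$ almost everywhere for $\mu_0$ and for $m$, $m(h)=1$, and
$$\|\lambda^{-n}\cL_\phi^nF-m(F)h\|_{\cB}\le C\theta^n\|F\|_{\cB}
\qquad\text{for }F\in\cB,\ n\ge0;$$

$(iii)$ $\mu_\phi:=hm$ is invariant, and for $F\in\cC^\gamma$ and bounded Borel
$G$,
$$|\mu_\phi(F\cdot G\circ f^n)-\mu_\phi(F)\mu_\phi(G)|
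\le C\theta^n\|F\|_{\cC^\gamma}\|G\|_\infty .$$
\end{theorem}

By $(ii)$, $m$ is the limit of the normalised measures $e^{S_n\phi}(f^n)^*\mu_0$,
and $h$ is the limit of $\lambda^{-n}\cL_\phi^n1$. So $\mu_\phi$ does not depend
on $\cB$. For $\phi=0$ it is the equilibrium measure of $f$. That measure is due to
Russakovskii--Shiffman, Guedj and Dinh--Sibony \cite{RS,Guedj,DS-tm} for projective
or K\"ahler $X$, and to Vu \cite{Vu} in general. Its exponential mixing and its
central limit theorem are proved in \cite{DS-decay,Vu}.

For non-constant weights, earlier work concerns holomorphic maps. Rational maps of
$\P^1$ were treated by Denker--Urba\'nski, Przytycki and Haydn \cite{DU,Prz,Haydn}.
Endomorphisms of $\P^k$ were studied, under additional conditions on $f$ and
$\phi$, by Urba\'nski--Zdunik and Szostakiewicz--Urba\'nski--Zdunik \cite{UZ,SUZ}.
The closest results are those of Bianchi--Dinh \cite{BD1,BD2}. They obtain a
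spectral gap, the uniqueness of the equilibrium state and the limit theorems below
for endomorphisms of $\P^k$ and weights satisfying \eqref{eq-osc}, provided that
the local degrees of $f^n$ grow subexponentially. We remove this condition, allow
points of indeterminacy, and allow any compact complex manifold.

Bianchi and Dinh work with continuous functions and get uniform convergence. This
cannot hold in our generality, see Section \ref{sec-ex}. They also treat some
weights which are not H\"older, which we do not.

\begin{theorem}\label{th-limit}
The pressure is real analytic on the open set of admissible weights of
$\cC^\gamma$, and its derivative at $\phi$ is $\mu_\phi$. Let $\phi$ be admissible
and let $g$ be a real H\"older function with $\mu_\phi(g)=0$ which is not of the
form $v\circ f-v$ with $v\in L^2(\mu_\phi)$. Then
$\sigma^2:=\lim n^{-1}\mu_\phi((S_ng)^2)$ exists and is positive, and the following
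hold.

$(i)$ Uniformly in $s\in\R$,
$$\mu_\phi\{S_ng\le s\sigma\sqrt n\}
=\frac1{\sqrt{2\pi}}\int_{-\infty}^se^{-t^2/2}dt+O(n^{-1/2}).$$

$(ii)$ There is $z_0>0$ such that for all small $s>0$,
$$\lim_{n\to\infty}\frac1n\log\mu_\phi\{S_ng>ns\}
=-\max_{0\le z\le z_0}\big(zs-P(\phi+zg)+P(\phi)\big)<0 .$$

$(iii)$ Suppose that no function $e^{itg}$, $t\in\R\setminus\{0\}$, is
$\mu_\phi$-almost everywhere equal to $c\,(v\circ f)/v$ with $c$ constant and $v$
Borel of modulus one. Then for every bounded interval $J$, uniformly in $s\in\R$,
$$\sigma\sqrt{2\pi n}\ \mu_\phi\{S_ng\in s+J\}=|J|\,e^{-s^2/(2\sigma^2n)}+o(1).$$
\end{theorem}

To our knowledge, $(i)$ and $(iii)$ are new for meromorphic maps even when
$\phi=0$.

Let $X_n$ be the Zariski open set of points $x$ such that
$x,\dots,f^{n-1}(x)\notin I$, and $X_\infty:=\bigcap X_n$. By an \emph{invariant
measure} we mean an invariant probability measure of $f:X_\infty\to X_\infty$. Its
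entropy is denoted by $\Ent(\nu)$.

\begin{theorem}\label{th-var}
Assume that $X$ is K\"ahler and $\phi$ is admissible. Then every invariant measure
$\nu$ satisfies $\Ent(\nu)+\nu(\phi)\le P(\phi)$, with equality if and only if
$\nu=\mu_\phi$.
\end{theorem}

We do not require $\log\dist(\cdot,I)$ to be $\nu$-integrable. Uniqueness can fail
when \eqref{eq-osc} is an equality. For $\phi=0$ see \cite{BrD,Guedj,DNT}, and see
\cite{LZ} for recent work on measures of maximal entropy of meromorphic maps. We
make no claim about Theorem \ref{th-var} on non-K\"ahler manifolds.

We start from the idea used in \cite{Vu}, which goes back to \cite{DS-decay}: take
test functions in a Sobolev space. The form $i\partial u\wedge\bar\partial u$
behaves well under $f_*$ by the Cauchy--Schwarz inequality, its mass grows like
$d_{k-1}^n$, and it does not increase when $u$ is truncated. No cohomology is
involved.

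With a weight, the Leibniz rule produces a term $|u|^2\omega$, which the Sobolev
norm does not control. We therefore use Sobolev functions to \emph{dominate} test
functions. Modulo bounded functions, $f_*$ grows only at the rate $d_{k-1}$ on the
resulting lattice, and for bounded functions the Leibniz term is harmless.
Dominating by \emph{squares} is what gives the whole range \eqref{eq-osc}. The last
step is a real interpolation. Dynamical Sobolev norms and interpolation already
play a central role in \cite{BD2}.

The lattice is introduced in Section \ref{sec-D}. Theorems \ref{th-gap} and
\ref{th-limit} are proved in Section \ref{sec-B}, and Theorem \ref{th-var} in
Section \ref{sec-var}. Section \ref{sec-ex} contains examples.

\section{Functions dominated by Sobolev functions}\label{sec-D}

Assume $d_k>d_{k-1}$ and fix $\delta\in(d_{k-1},d_k)$. We take for $\omega$ a
Gauduchon metric, so that $\ddc\omega^{k-1}=0$ \cite{Gau}, where
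$\ddc=\frac i\pi\partial\bar\partial$. The letter $C$ denotes constants which
depend neither on $n$ nor on the test functions. Constants $C_n$ may depend on $n$.

Let $\pi_1,\pi_2$ be the projections from the graph of $f$ to $X$. If $V$ is a
proper analytic subset of $X$, so is $f(V):=\pi_2(\pi_1^{-1}V)$. Fix a non-empty
proper analytic set $\Sigma\supset f(I)$ outside which $\pi_2$ is an unramified
covering. Put
$$\Sigma_1:=\Sigma,\qquad \Sigma_{n+1}:=\Sigma\cup f(\Sigma_n),\qquad
\Sigma_\infty:=\textstyle\bigcup_n\Sigma_n .$$
Near each point outside $\Sigma_n$, the map $f^n$ has $d_k^n$ holomorphic inverse
branches. The operator $f^n_*$ on functions and forms is the sum of the pull-backs
by these branches. A property holds \emph{generically} if it holds outside a
countable union of proper analytic sets. Generic inequalities are preserved by
$f_*$.

Consider the positive form
$$\Theta:=\sum_{n\ge0}\delta^{-n}(f^n)^*\omega^{k-1}.$$
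It has $L^1$ coefficients, $\Theta\ge\omega^{k-1}$ and $f^*\Theta\le\delta\Theta$.
Hence, for every positive $(1,1)$-form $R$ with measurable coefficients,
\begin{equation}\label{eq-push}
\int_X f^n_*R\wedge\Theta=\int_XR\wedge(f^n)^*\Theta\le\delta^n\int_XR\wedge\Theta .
\end{equation}
Moreover, $\Theta-\delta^{-j}(f^j)^*\Theta$ is a finite sum of pull-backs of smooth
forms, so
\begin{equation}\label{eq-finite}
\int_X(f^j)^*\omega\wedge\Theta<\infty\qquad\text{for every }j\ge0 .
\end{equation}

Let $\Lip$ be the space of complex functions which are defined and locally
Lipschitz outside some proper analytic set. For $G=G_1+iG_2\in\Lip$ with $G_1,G_2$
real, put
$$Q(G):=i\partial G_1\wedge\bar\partial G_1+i\partial G_2\wedge\bar\partial G_2,
\qquad \cE(G):=\int_XQ(G)\wedge\Theta .$$
An inequality $|dG|^2\le\sum c_j|dG^{(j)}|^2$ on real tangent vectors implies
$Q(G)\le\sum c_jQ(G^{(j)})$. Let $W$ be the space of real $u\in\Lip$ with
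$\cE(u)<\infty$. By \cite[Prop.~3.1]{DS-decay}, a function whose gradient is square
integrable outside an analytic set lies in $W^{1,2}(X)$. So we may put
$\|u\|_W^2:=\mu_0(u^2)+\cE(u)$, and the Poincar\'e inequality gives
\begin{equation}\label{eq-poincare}
\|u-\mu_0(u)\|_W^2\le C\,\cE(u).
\end{equation}
The Euclidean norm is $1$-Lipschitz. With \eqref{eq-push}, this gives for
$u,u_j\in W$
\begin{equation}\label{eq-sqrt}
\Big\|\Big(\sum_{j\le N}u_j^2\Big)^{1/2}\Big\|_W^2\le\sum_{j\le N}\|u_j\|_W^2,
\qquad \cE\big((f^n_*u^2)^{1/2}\big)\le\delta^n\cE(u).
\end{equation}

\begin{definition}
For a Borel function $F$, let $\|F\|_D$ be the infimum of $\sum_j\|u_j\|_W^2$ over
all sequences $(u_j)$ in $W$ such that $|F|\le\sum_ju_j^2$ generically. Let $D$ be
the space of functions with $\|F\|_D<\infty$, modulo those with $\|F\|_D=0$.
\end{definition}

This is the space of integrable functions for a capacity; compare \cite{Vigny}. If
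$|F|\le\sum_j|F_j|$, then $\|F\|_D\le\sum_j\|F_j\|_D$. It follows that absolutely
convergent series converge in $D$, so $D$ is a Banach lattice. We have
$\mu_0(|F|)\le\|F\|_D\le\|F\|_\infty$.

We call a probability measure $\nu$ \emph{$A$-adapted} if $\nu(|F|)\le A\|F\|_D$ for
all $F$. It then has no mass on proper analytic sets, and $A\ge1$. For a Borel set
$K$ with $\nu(K)>0$, the normalised restriction of $\nu$ to $K$ is
$A/\nu(K)$-adapted.

\begin{lemma}\label{le-basic}
If $\nu$ is $A$-adapted and $u\in W$, then
$$\|f^n_*u^2\|_D\le CA\delta^n\cE(u)+C\nu(f^n_*u^2),$$
where $C$ does not depend on $\nu$ or $A$.
\end{lemma}

\proof
Put $v:=(f^n_*u^2)^{1/2}$ and $c:=\mu_0(v)$. By \eqref{eq-poincare},
$$c^2\le2\nu(v^2)+2\nu((v-c)^2)\le2\nu(v^2)+CA\,\cE(v).$$
Since $\|v^2\|_D\le\|v\|_W^2\le2c^2+C\cE(v)$, we conclude by \eqref{eq-sqrt}.
\endproof

The next lemma says that $f_*$ grows at most like $\delta$ modulo bounded
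functions.

\begin{lemma}\label{le-mod}
The operator $f_*$ is bounded on $D$, and for every $F\in D$,
$$f^n_*|F|\le C_n\|F\|_D+F'\qquad\text{with }F'\ge0,\quad
\|F'\|_D\le C\delta^n\|F\|_D .$$
\end{lemma}

\proof
Let $u\in W$ with $\|u\|_W=1$ and put $v:=(|u|-s)^+$. We have
$\mu_0\{|u|>s\}\le s^{-2}$, and
$$\mu_0\{f^n_*v^2>0\}\le\int_{\{|u|>s\}}(f^n)^*\mu_0 .$$
The measure $(f^n)^*\mu_0$ is finite and absolutely continuous. So there is
$s=s_n$, independent of $u$, for which the right-hand side is at most $1/2$. Apply
Lemma \ref{le-basic} to the normalised restriction of $\mu_0$ to
$\{f^n_*v^2=0\}$. We get $\|f^n_*v^2\|_D\le C\delta^n$. Also,
$f^n_*u^2\le2d_k^ns_n^2+2f^n_*v^2$. It remains to rescale these estimates and to
sum them over a sequence $(u_j)$ dominating $F$.
\endproof

By \cite[Lemma 2.1]{DP}, every proper analytic set is the polar set of a
quasi-p.s.h.\ function $\psi$. One can take $\psi$ smooth outside this set, and
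locally equal to $\log\sum|F_i|+O(1)$, where the $F_i$ generate its ideal. By
\cite{BK}, a function $\psi$ with $\ddc\psi\ge-A\omega$, $A>0$, is a decreasing
limit of smooth functions with the same property. The following use of the
Gauduchon metric is taken from \cite{Vu}.

\begin{lemma}\label{le-limit}
A weak limit $\nu$ of $A$-adapted measures is $A$-adapted and has no mass on
pluripolar sets.
\end{lemma}

\proof
Let $\psi\le-2$ be quasi-p.s.h., and let $\psi_j\le-1$ be smooth functions
decreasing to $\psi$ with $i\partial\bar\partial\psi_j\ge-C\omega$. The functions
$u_j:=\log(-\psi_j)$ satisfy
$$Q(u_j)=\psi_j^{-1}i\partial\bar\partial\psi_j-i\partial\bar\partial u_j
\le C\omega-i\partial\bar\partial u_j .$$
Stokes' formula on a desingularisation of the graph of $f^n$ gives
$\int i\partial\bar\partial u_j\wedge(f^n)^*\omega^{k-1}=0$. Hence
$\cE(u_j)\le C\int\omega\wedge\Theta$. Since $u_j^2\le C|\psi|$, the sequence
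$(u_j)$ is bounded in $W$. The $u_j$ are continuous, so
$\nu(u_j^2)\le A\|u_j\|_W^2$ is bounded. By monotone convergence,
$\nu\{\psi=-\infty\}=0$.

Now let $u\in W$. Extend $u^2$ by zero on an analytic set outside which it is
continuous. The extension is lower semicontinuous, so $\nu(u^2)\le A\|u\|_W^2$.
Generic inequalities hold $\nu$-almost everywhere, and therefore $\nu$ is
$A$-adapted.
\endproof

\section{The space $\cB$}\label{sec-B}

Fix an admissible $\phi\in\cC^\gamma$. After adding a constant, we assume
$\max\phi=0$. Choose $\delta$ with $d_{k-1}<\delta<e^{P(\phi)}$, and write
$\cL:=\cL_\phi$. For now, $\lambda$ denotes the spectral radius of $\cL$ on $D$.
Clearly $\lambda\ge e^{P(\phi)}$; equality is proved in Proposition
\ref{pr-conformal}.

We also consider complex functions $w\in\cC^\gamma$ with $|w|\le e^\phi$ and the
operators $\cL_{[w]}F:=f_*(wF)$. They satisfy
$$|\cL_{[w]}^nF|\le\cL^n|F|\le f^n_*|F| .$$
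Constants may depend on $w$.

Fix $0<\beta\le1$ so small that
$\rho_1:=(\delta d_k^\beta)^{1/(1+\beta)}<\lambda$, and put
$\alpha:=\min(\beta,\gamma)/2$. For $\lambda_1>\lambda$ put
$\rho_2:=\lambda_1(\delta/\lambda_1)^{\alpha/(2+2\alpha)}$. We fix $\lambda_1$ so
close to $\lambda$ that there is $\rho_3>\max(\rho_1,\rho_2)$ with
$$\rho:=(\rho_3\lambda_1)^{1/2}<\lambda .$$
We have $\|\cL^n\|_D\le C\lambda_1^n$.

Let $W_b$ be the algebra of bounded $G\in\Lip$ with $\cE(G)<\infty$. For
$G\in W_b$ put
$$[G]:=\inf_H\Big\{\|H\|_D+\int_XH^{-1}Q(G)\wedge\Theta\Big\},$$
where $H\in D$ is non-negative, and positive almost everywhere. This is a
seminorm, by the inequality
\begin{equation}\label{eq-convex}
\frac{|a+a'|^2}{H+H'}\le\frac{|a|^2}{H}+\frac{|a'|^2}{H'} .
\end{equation}
It does not increase when $G$ is composed with a $1$-Lipschitz map of $\C$, and
$\mu_0(|\nabla G|)\le C[G]$.

In the infimum one may replace $\|H\|_D$ by $\|u\|_W^2$ and $H$ by $u^2$, where
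$u\in W$ is positive. Indeed, if $H\le\sum u_j^2$, take
$u^2=\epsilon+\sum_{j\le N}u_j^2$. Then use \eqref{eq-sqrt} and dominated
convergence as $N\to\infty$, which applies because $\cE(G)<\infty$.

\begin{definition}
For $F\in D$ put
\begin{align*}
\|F\|_\beta&:=\sup_{0<t\le1}t^{-\beta}\inf_{s\ge0}
\big\{\|(|F|-s)^+\|_D+t^{1+\beta}s\big\},\\
|F|_\alpha&:=\sup_{0<t\le1}t^{-\alpha}\inf_{G\in W_b}
\big\{\|F-G\|_D+t^{1+\alpha}[G]\big\}.
\end{align*}
Let $\cB$ be the space of $F\in D$ with $\|F\|:=\|F\|_\beta+|F|_\alpha<\infty$.
\end{definition}

Both quantities are suprema of continuous seminorms on $D$, and
$\|F\|_D\le\|F\|_\beta$. Hence $\cB$ is a Banach space. It contains the constants.
Neither quantity increases when $F$ is composed with a $1$-Lipschitz map of $\C$
fixing $0$. Note that
\begin{equation}\label{eq-tail}
\|F\|_\beta<b\quad\Longrightarrow\quad\|(|F|-b/t)^+\|_D\le bt^\beta
\quad\text{for }0<t\le1 .
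\end{equation}

\begin{lemma}\label{le-approx}
If $|F|_\alpha<a$, $\|F\|_\beta<b$ and $t,t'\in(0,1]$, there is $G\in W_b$ with
$$[G]\le a/t',\qquad\|G\|_\infty\le bt^{-1/2},\qquad
\|F-G\|_D\le a\,t'^{\,\alpha}+b\,t^{\beta/2}.$$
\end{lemma}

\proof
Choose $G_0$ with $[G_0]\le a/t'$ and $\|F-G_0\|_D\le a\,t'^{\,\alpha}$. Let $G$ be
its radial projection to the disc of radius $s:=bt^{-1/2}$. Then
$|F-G|\le(|F|-s)^++|F-G_0|$, and we apply \eqref{eq-tail} with $t^{1/2}$ in place
of $t$.
\endproof

\begin{lemma}\label{le-leibniz}
Let $n\ge0$ and $v,G\in W_b$ with $|v|\le2e^{S_n\phi}$. Then $f^n_*(vG)\in W_b$ and
$$[f^n_*(vG)]\le C(\lambda_1\delta)^{n/2}[G]+C_n\|G\|_\infty\,\cE(v)^{1/2}.$$
\end{lemma}

\proof
The first assertion follows from \eqref{eq-push}. Let $H$ be as in the definition
of $[G]$. The differential of $f^n_*(vG)$ is $\sum v\,dG+\sum G\,dv$, where the
sums run over the inverse branches. As $|v|\le2e^{S_n\phi}\le2$, we have
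$$\Big|\sum v\,dG\Big|^2\le4\,\cL^nH\sum\frac{|dG|^2}H,\qquad
\Big|\sum G\,dv\Big|^2\le d_k^n\|G\|_\infty^2\sum|dv|^2 .$$
Use the function $c\,\cL^nH+c'$, with constants $c,c'>0$, in the definition of
$[f^n_*(vG)]$. By \eqref{eq-convex} and \eqref{eq-push},
$$[f^n_*(vG)]\le Cc\lambda_1^n\|H\|_D
+\frac{4\delta^n}c\int H^{-1}Q(G)\wedge\Theta
+c'+\frac{(d_k\delta)^n}{c'}\|G\|_\infty^2\,\cE(v).$$
Take $c=(\delta/\lambda_1)^{n/2}$ and optimise over $c'$ and $H$.
\endproof

\begin{lemma}\label{le-chain}
Multiplication $\cC^\gamma\times\cB\to\cB$ is bounded, and for $F\in\cB$,
\begin{align}
\|\cL_{[w]}^nF\|_\beta&\le C\rho_1^n\|F\|_\beta+C_n\|F\|_D,\label{eq-LY1}\\
|\cL_{[w]}^nF|_\alpha&\le C\rho_2^n|F|_\alpha+C_n\|F\|_\beta .\label{eq-LY2}
\end{align}
\end{lemma}

\proof
In both suprema, the values $t\ge t_n$ contribute at most $C_n\|F\|_D$, as we see
by taking $s=0$ or $G=0$. So we only consider $t\le t_n$, where $t_n>0$ is small
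and independent of $F$.

Assume $\|F\|_\beta<1$ and put $t':=t(d_k/\delta)^{n/(1+\beta)}$. By
\eqref{eq-tail}, $|F|\le1/t'+F_1$ with $\|F_1\|_D\le t'^{\,\beta}$. For small
$t_n$, Lemma \ref{le-mod} gives
$$f^n_*|F|\le2d_k^n/t'+F_2,\qquad
\|F_2\|_D\le C\delta^nt'^{\,\beta}=C\rho_1^nt^\beta .$$
Since $t^{1+\beta}d_k^n/t'=\rho_1^nt^\beta$, we obtain \eqref{eq-LY1}.

By convolution in charts, there is a smooth function $w'$ with
$$\|w'\|_\infty\le\|w\|_\infty,\qquad \|w-w'\|_\infty\le Ct^{\gamma/2},\qquad
\|w'\|_{\cC^1}\le Ct^{-1/2}.$$
Put $w_n:=\prod_{j<n}w\circ f^j$ and $v:=\prod_{j<n}w'\circ f^j$. Then
$|v-w_n|\le C_nt^{\gamma/2}$, so $|v|\le2e^{S_n\phi}$ if $t_n$ is small. By
\eqref{eq-finite}, $\cE(v)^{1/2}\le C_nt^{-1/2}$.

Let $a>|F|_\alpha$, $b>\|F\|_\beta$ and
$\kappa:=(\delta/\lambda_1)^{n/(2+2\alpha)}$. Take $G$ from Lemma \ref{le-approx}
with $t'=\kappa t$, and put $G':=f^n_*(vG)$. We have
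$$\cL_{[w]}^nF-G'=f^n_*((w_n-v)F)+f^n_*(v(F-G)).$$
With Lemma \ref{le-leibniz}, this gives
$$\|\cL_{[w]}^nF-G'\|_D\le C\lambda_1^n\kappa^\alpha a\,t^\alpha+C_nb\,t^\alpha,
\qquad [G']\le\frac{C(\lambda_1\delta)^{n/2}a}{\kappa t}+\frac{C_nb}t .$$
Since $\lambda_1^n\kappa^\alpha=(\lambda_1\delta)^{n/2}/\kappa=\rho_2^n$, we obtain
\eqref{eq-LY2}.

Finally, let $w$ be any function in the unit ball of $\cC^\gamma$. The same
computation, with $t'=t\in(0,1]$, $G':=w'G$ and the case $n=0$ of Lemma
\ref{le-leibniz}, gives $|wF|_\alpha\le C\|F\|$ with $C$ independent of $w$.
Clearly $\|wF\|_\beta\le\|F\|_\beta$.
\endproof

\begin{lemma}\label{le-weak}
If $\nu$ is $A$-adapted and $F\in\cB$, then
$$\big\|\cL^n|F|\big\|_D\le CA\rho_2^n|F|_\alpha+C\nu(f^n_*|F|),$$
where $C$ does not depend on $\nu$ or $A$.
\end{lemma}

\proof
We may assume $F\ge0$ and $|F|_\alpha<1$. Put
$t:=(\delta/\lambda_1)^{n/(2+2\alpha)}$ and $\epsilon:=(\delta/\lambda_1)^{n/2}$.
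There are $G\in W_b$ with $G\ge0$, functions $u_j\in W$ and a positive $u\in W$
such that
$$|F-G|\le\sum_ju_j^2,\qquad\sum_j\|u_j\|_W^2<t^\alpha,\qquad
\|u\|_W^2+\int u^{-2}Q(G)\wedge\Theta<\frac1t .$$
Put $U_N:=(\sum_{j\le N}u_j^2)^{1/2}$ and $R_N:=\sum_{j>N}u_j^2$, and define
$$v:=\big(\sqrt G-\sqrt\epsilon\,u-U_N\big)^+ .$$
This function is unchanged if $G$ is replaced by $\max(G,\epsilon u^2)$, so
$v\in\Lip$. On $\{v>0\}$ we have $G>\epsilon u^2$, whence
$$Q(v)\le3\Big(\frac{Q(G)}{4\epsilon u^2}+\epsilon Q(u)+Q(U_N)\Big),\qquad
\cE(v)\le\frac C{\epsilon t}.$$
Moreover,
$$v^2\le(G-U_N^2)^+\le F+R_N,\qquad F\le3v^2+3\epsilon u^2+4\sum_ju_j^2 .$$
Applying Lemma \ref{le-basic} to $v$, we get
$$\|\cL^nF\|_D\le\frac{CA\delta^n}{\epsilon t}+C\nu(f^n_*F)+CA\|f^n_*R_N\|_D
+C\lambda_1^n\Big(\frac\epsilon t+t^\alpha\Big).$$
The third term tends to $0$ as $N\to\infty$. Finally,
$\delta^n/(\epsilon t)=\lambda_1^n\epsilon/t=\lambda_1^nt^\alpha=\rho_2^n$.
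\endproof

\begin{proposition}\label{pr-LY}
If $\nu$ is $A$-adapted and $F\in\cB$, then
\begin{equation}\label{eq-LY}
\|\cL_{[w]}^{2n}F\|\le CA\rho^{2n}\|F\|+C_n\nu(f^n_*|F|).
\end{equation}
The essential spectral radius of $\cL_{[w]}$ on $\cB$ is at most $\rho$.
\end{proposition}

\proof
Fix $N$ such that $C\rho_1^N$ and $C\rho_2^N$ in Lemma \ref{le-chain} are at most
$\rho_3^N/2$. For a large constant $B$, the equivalent norm
$\|F\|':=|F|_\alpha+B\|F\|_\beta$ satisfies
$\|\cL_{[w]}^NF\|'\le\rho_3^N\|F\|'+C_N\|F\|_D$. Iterating, we get
$$\|\cL_{[w]}^nF\|\le C\rho_3^n\|F\|+C\lambda_1^n\|F\|_D\le C\lambda_1^n\|F\| .$$
Apply the first inequality to $\cL_{[w]}^nF$ in place of $F$ and use Lemma
\ref{le-weak}. This proves \eqref{eq-LY}.

We claim that the unit ball of $\cB$ is totally bounded for the seminorm
$p_n(F):=\mu_0(f^n_*|F|)$, which is at most $C_n\|F\|_D$. By Lemma
\ref{le-approx}, this ball is arbitrarily close in $D$ to a subset of $W_b$ which
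is bounded in $L^\infty$ and in $W^{1,1}(X)$. By Rellich's theorem, such a subset
is totally bounded in $L^1(\mu_0)$. Being bounded in $L^\infty$, it is also totally
bounded in $L^1((f^n)^*\mu_0)$. This proves the claim.

By \eqref{eq-LY} for $\nu=\mu_0$, the image of the unit ball under
$\cL_{[w]}^{2n}$ is therefore covered by finitely many sets of diameter
$C\rho^{2n}$. As in \cite{Hennion}, Nussbaum's formula \cite{Nuss} gives the bound
on the essential spectral radius.
\endproof

We construct $m$ by the Patterson--Sullivan method.

\begin{proposition}\label{pr-conformal}
We have $\lambda=e^{P(\phi)}$. There is an adapted measure $m$, without mass on
pluripolar sets, such that $m(\cL F)=\lambda m(F)$ for all Borel $F\ge0$.
\end{proposition}

\proof
Put $Z_n:=\mu_0(\cL^n1)$. On non-negative functions, $f^N_*\le C_N\cL^N$. So for a
large fixed $N$, \eqref{eq-LY} and Lemma \ref{le-mod} give
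\begin{align*}
\|\cL^{n+2N}1\|&\le\tfrac12\lambda^{2N}\|\cL^n1\|+C_NZ_{n+N},\\
\|\cL^{n+N}\|_D&\le\tfrac12\lambda^N\|\cL^n\|_D+C_N\|\cL^n1\|_D .
\end{align*}
If $\sum\lambda^{-n}Z_n$ were finite, so would be $\sum\lambda^{-n}\|\cL^n1\|$, and
then $\sum\lambda^{-n}\|\cL^n\|_D$. This is impossible, as
$\|\cL^n\|_D\ge\lambda^n$. Hence $\sum\lambda^{-n}Z_n=\infty$ and
$\lambda=e^{P(\phi)}$.

For $z>\lambda$ put $Z(z):=\sum z^{-n}Z_n$ and
$m_z(F):=Z(z)^{-1}\sum z^{-n}\mu_0(\cL^nF)$. This is an adapted probability
measure. Let $A_z<\infty$ be its best constant. For every $N$,
\begin{equation}\label{eq-mz}
m_z(F)=z^{-N}m_z(\cL^NF)+Z(z)^{-1}\sum_{n<N}z^{-n}\mu_0(\cL^nF).
\end{equation}
By Lemma \ref{le-mod}, $A_z\le C(\delta/\lambda)^NA_z+C_N$. Taking $N$ large, we
see that $A_z$ is bounded independently of $z$.

Let $m$ be a weak limit of the $m_z$ as $z$ decreases to $\lambda$. Lemma
\ref{le-limit} applies to $m$. If $F$ is continuous, then $\cL F$ is bounded and
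continuous outside $\Sigma$, and $m(\Sigma)=0$. Since $Z(z)\to\infty$,
\eqref{eq-mz} with $N=1$ gives $m(\cL F)=\lambda m(F)$. Both sides define finite
measures, so the identity extends to Borel functions.
\endproof

We draw two consequences. First, $m(f^n_*|F|)\le C_nm(|F|)$. Suppose
$\cL_{[w]}F=\zeta F$ with $F\in\cB\setminus\{0\}$ and $|\zeta|\ge\lambda$. Then
\eqref{eq-LY} with $\nu=m$ and the inequality $m(|\cL_{[w]}F|)\le\lambda m(|F|)$
show that
\begin{equation}\label{eq-eigen}
m(|F|)>0\qquad\text{and}\qquad|\zeta|=\lambda .
\end{equation}
Second, for $F\in\cB$ with $F\ge0$ and $m(F)>0$, and for every adapted $\nu$,
\begin{equation}\label{eq-positive}
\nu\{\cL^nF=0\}\longrightarrow0 .
\end{equation}
Indeed, suppose that $K:=\{\cL^nF=0\}=\{f^n_*F=0\}$ has measure $\nu(K)>0$. Lemma
\ref{le-weak}, applied to the normalised restriction of $\nu$ to $K$, gives
$$\lambda^nm(F)\le C\|\cL^nF\|_D\le C\nu(K)^{-1}\rho_2^n|F|_\alpha ,$$
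and $\rho_2<\lambda$.

\begin{proof}[End of the proof of Theorem \ref{th-gap}]
Assertion $(i)$ follows from Lemma \ref{le-chain} and Proposition
\ref{pr-conformal}.

We show that the spectral radius of $\cL$ on the invariant hyperplane
$\ker m\subset\cB$ is less than $\lambda$. Otherwise, by Proposition \ref{pr-LY}
and \eqref{eq-eigen}, there is an eigenvector $F$ with an eigenvalue of modulus
$\lambda$, such that $m(F)=0$ and $m(|F|)>0$. After multiplying $F$ by a constant,
both functions $F^\pm:=(\operatorname{Re}F)^\pm\in\cB$ have positive integral. By
\eqref{eq-positive}, for large $n$ the functions $\cL^nF^+$ and $\cL^nF^-$ are both
positive on a set of positive $m$-measure. On this set $|\cL^nF|<\cL^n|F|$.
Integrating, we get $\lambda^nm(|F|)<\lambda^nm(|F|)$, a contradiction.

Since $\cL1-\lambda\in\ker m$, we can put
$h:=1+(\lambda-\cL|_{\ker m})^{-1}(\cL1-\lambda)$. Then $\cL h=\lambda h$ and
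$m(h)=1$. The estimate in $(ii)$ follows because $F-m(F)h\in\ker m$. In particular
$h=\lim\lambda^{-n}\cL^n1\ge0$. By \eqref{eq-positive}, $h>0$ almost everywhere for
$\mu_0$ and for $m$.

The measure $\mu_\phi=hm$ is carried by $X_\infty$, and
$$\mu_\phi(F\cdot G\circ f^n)=m\big(G\,\lambda^{-n}\cL^n(Fh)\big).$$
For $F=1$ this is the invariance of $\mu_\phi$. Together with $(i)$ and $(ii)$, it
gives $(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-limit}]
We use the spectral method of Nagaev and Guivarc'h, see \cite{HH}. Take $\gamma$ to
be a common H\"older exponent of $\phi$ and $g$. The function $P$ is $1$-Lipschitz
for the uniform norm, so admissibility is an open condition.

By Lemma \ref{le-chain}, $\varphi\mapsto\cL_{\phi+\varphi}=\cL(e^\varphi\,\cdot)$
is a holomorphic map from $\cC^\gamma(X,\C)$ to the bounded operators on $\cB$. By
the perturbation theory of a simple isolated eigenvalue \cite{Kato}, for small
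$\varphi$ we have
$$\lambda^{-n}\cL_{\phi+\varphi}^n=e^{n\Lambda(\varphi)}\Pi_\varphi+O(\theta_1^n),
\qquad\theta_1<1 .$$
Here $\Lambda$ and the rank one projection $\Pi_\varphi$ are holomorphic,
$\Lambda(0)=0$ and $\Pi_0F=m(F)h$. Apply this to $1$ and integrate against $\mu_0$.
As $\mu_0(h)>0$, we get $P(\phi+\varphi)=P(\phi)+\Lambda(\varphi)$ for small real
$\varphi$. So $P$ is real analytic.

Let $g$ be any real function in $\cC^\gamma$ and write $\Lambda(z)$ for
$\Lambda(zg)$. For $z\in\C$ with $|z|\le z_0$,
\begin{equation}\label{eq-char}
\mu_\phi(e^{zS_ng})=m(\lambda^{-n}\cL^n_{\phi+zg}h)
=c(z)e^{n\Lambda(z)}+O(|z|\theta_1^n),
\end{equation}
with $c$ holomorphic and $c(0)=1$. The factor $|z|$ comes from the Schwarz lemma.
Differentiating at $0$ gives $\Lambda'(0)=\mu_\phi(g)$. If this is zero, it also
gives $\mu_\phi((S_ng)^2)=n\Lambda''(0)+O(1)$, so $\sigma^2=\Lambda''(0)$. If
$\sigma=0$, the sums $S_ng$ are bounded in $L^2(\mu_\phi)$. A weak limit $v$ of the
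Ces\`aro means of $-S_ng$ then satisfies $g=v\circ f-v$. So $\sigma>0$ under our
hypothesis.

After reducing $z_0$, \eqref{eq-char} gives, for real $|t|\le z_0\sqrt n$,
$$\big|\mu_\phi(e^{itS_ng/\sqrt n})-e^{-\sigma^2t^2/2}\big|
\le Cn^{-1/2}\big((|t|+|t|^3)e^{-\sigma^2t^2/4}+|t|\theta_1^n\big).$$
Esseen's smoothing inequality yields $(i)$. For real $z$, \eqref{eq-char} says that
$n^{-1}\log\mu_\phi(e^{zS_ng})\to\Lambda(z)$, and $\Lambda$ is smooth and strictly
convex near $0$. The local G\"artner--Ellis theorem \cite[Ch.~XIII]{HH} yields
$(ii)$.

For $(iii)$, let $t\ne0$ and $w:=e^{\phi+itg}$. Suppose that $\cL_{[w]}$ has
spectral radius at least $\lambda$. By Proposition \ref{pr-LY} and
\eqref{eq-eigen}, there is $F\in\cB$ with $\cL_{[w]}F=\zeta F$, $|\zeta|=\lambda$
and $m(|F|)>0$. The two sides of $\lambda|F|\le\cL|F|$ have the same integral, so
they agree $m$-almost everywhere. Theorem \ref{th-gap} then gives $|F|=m(|F|)h>0$
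$m$-almost everywhere. With $v:=F/|F|$ we have
$$\zeta\,m(|F|)=m(\bar v\,\cL_{[w]}F)
=\lambda\,m\big((\bar v\circ f)\,e^{itg}\,v\,|F|\big).$$
This forces $e^{itg}=\zeta\lambda^{-1}(v\circ f)/v$ almost everywhere, contrary to
the hypothesis.

So the spectral radius is less than $\lambda$ for all $t\ne0$. By its upper
semicontinuity, $\mu_\phi(e^{itS_ng})$ decays exponentially, uniformly on compact
subsets of $\R\setminus\{0\}$. Together with \eqref{eq-char} and Fourier inversion,
this gives the analogue of $(iii)$ for integrable test functions whose Fourier
transform has compact support. The case of intervals follows by the usual
approximation from above and below, see \cite{HH} or \cite[\S10.2]{Breiman}.
\end{proof}

\section{Equilibrium states on K\"ahler manifolds}\label{sec-var}

In this section $\omega$ is a K\"ahler form, and $\phi,\delta,\lambda,\cL$ are as
above. The sequence $(d_q)$ is log-concave \cite{Guedj,DN}, so $d_q<\delta$ for all
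$q<k$. Put $\omega_j:=(f^j)^*\omega$. Products of these forms are taken pointwise.
They define positive closed currents with $L^1$ coefficients, being direct images
of smooth forms from a desingularised graph.

We use the theorem of Dinh--Sibony \cite{DS-reg} that every positive closed
$(q,q)$-current $T$ is bounded above by a weak limit of smooth positive closed
forms of mass at most $C\|T\|$. As shown there, it implies that the pull-back of
$T$ on a Zariski open set where $f^n$ is locally biholomorphic has mass at most
$C\|T\|\,\|(f^n)^*\omega^q\|$.

\begin{lemma}\label{le-mixed}
Let $q<k$, $0\le n_1\le\dots\le n_q<n$ and
$R:=\omega_{n_1}\wedge\dots\wedge\omega_{n_q}$. Then $\|R\|\le C\delta^{n_q}$. If
$V$ is an irreducible analytic set of dimension $q$, then
$\int_{V\cap X_n}R\le C_V\delta^n$.
\end{lemma}

\proof
The first bound follows by induction on $q$, since
$$R=(f^{n_1})^*(\omega\wedge\omega_{n_2-n_1}\wedge\dots\wedge\omega_{n_q-n_1}).$$
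Let $T_j$ be the smooth forms associated with $[V]$. The form $R$ is continuous and
strongly positive on the open set $X_n$. Hence
$\int_{V\cap X_n}R\le\liminf\int_XT_j\wedge R$. The last integrals depend only on
cohomology classes, so they are at most $C_V\|R\|$.
\endproof

A subset of $X_\infty$ is \emph{$(n,\epsilon)$-separated} if any two of its points
$x\ne x'$ satisfy $\dist(f^jx,f^jx')>\epsilon$ for some $j<n$. We need two
classical facts.

\smallskip
(K) \emph{Let $\nu$ be ergodic and $b<\Ent(\nu)$. For small $\epsilon$, every set
of positive measure contains, for all large $n$, an $(n,\epsilon)$-separated set
with at least $e^{bn}$ points.}

This is the lower bound in Katok's formula \cite[Th.~1.1]{Katok}. Its proof does
not use the continuity of the map. One takes a finite partition of entropy greater
than $b$, and compact subsets of its atoms with total measure close to $1$. Typical
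orbits which stay $\epsilon$-close have the same itinerary except at a small
proportion of times. One concludes by the Shannon--McMillan--Breiman theorem.

\smallskip
(G) \emph{Let $V\subset X$ be irreducible of dimension $q$, possibly $X$ itself,
and let $a\in V\cap X_\infty$. The integral of $(\omega_0+\dots+\omega_{n-1})^q$
over the set of $x\in V\cap X_n$ with $\dist(f^jx,f^ja)<\epsilon/2$ for all $j<n$
is at least a constant $c(\epsilon)>0$, independent of $n$ and $a$.}

This is Gromov's observation \cite{Gromov}: apply Lelong's inequality to the
closure of $\{(x,\dots,f^{n-1}x):x\in V\cap X_n\}$ in $X^n$.

\smallskip
Gromov's method calls for a uniform bound on $\cL^n1$, and the bound
$O(\lambda^n)$ is false in general. We recover almost this bound after penalising
the visits to a small neighbourhood of an analytic set. The proof uses the inverse
branches on discs of Briend--Duval \cite{BrD}, in the local form of \cite{DNT}. Put
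$\kappa:=\lambda/d_k\le1$.

\begin{proposition}\label{pr-sup}
For every $\eta>0$ there is a proper analytic set $Y$ with the following property.
Let $\chi:X\to[\kappa,1]$ be continuous and equal to $\kappa$ near $Y$, and put
$\tilde\cL F:=\chi\,\cL F$. Then
$$M_n:=\sup_{X\setminus\Sigma_\infty}\tilde\cL^n1=O\big((\lambda e^\eta)^n\big).$$
\end{proposition}

\proof
\emph{Small discs.} Let $\psi$ be a quasi-p.s.h.\ function associated with $\Sigma$
as before Lemma \ref{le-limit}. Choose $A$ so that $T:=\ddc\psi+A\omega\ge2\omega$.
Let $\tau:\D\to X$ be holomorphic with $\tau(0)\notin\Sigma$. The measure
$\tau^*T$ dominates $\tau^*\omega$, and has an atom of mass at least $1$ at each
point of $\tau^{-1}(\Sigma)$. We call $\tau$ \emph{small} if the mass of $\tau^*T$
is less than $\epsilon$, where $0<\epsilon<1$. A small disc avoids $\Sigma$.

A holomorphic disc of small area $a$ has derivative $O(\sqrt a)$ on $\frac12\D$
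\cite[Lemma 4.3.1]{MS}. So we can fix $\epsilon$ such that every small disc
satisfies
\begin{equation}\label{eq-small}
|\phi(\tau(z))-\phi(\tau(0))|\le\eta\qquad\text{for }|z|\le1/2 .
\end{equation}

\emph{Counting lifts.} Take $y\notin\Sigma_\infty$. Choose coordinates centred at
$y$, defined on the ball of radius $2$, with distortion bounded independently of
$y$. For $\xi\in\P^{k-1}$ let $\Delta_\xi$ be the unit disc in the direction $\xi$.
For $0<r\le1$ let $\tau_0:\D\to\Delta_\xi$ be a linear parametrisation of the
subdisc of radius $r$.

A \emph{lift of order $l$} is a sequence of holomorphic discs
$\tau_0,\dots,\tau_l$ such that, for $j<l$, the disc $\tau_j$ is small and
$\tau_{j+1}$ lifts $\tau_j$ through the covering defined by $f$ over
$X\setminus\Sigma$. The lift is \emph{good} if $\tau_l$ is small, and \emph{bad}
otherwise. A good lift has exactly $d_k$ extensions of order $l+1$. Distinct lifts
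of order $l$ have distinct values $\tau_l(z)$ for every $z$.

Let $\psi_j$ be smooth functions decreasing to $\psi$ with
$T_j:=\ddc\psi_j+A\omega\ge0$, and put
$$a_l(\xi):=\liminf_{j\to\infty}\int_{\Delta_\xi\setminus\Sigma_l}f^l_*T_j .$$
The sum of the masses of $\tau_l^*T_j$ over all lifts of order $l$ is at most the
integral on the right. Since $\tau_l^*T_j\to\tau_l^*T$ weakly, there are at most
$a_l(\xi)/\epsilon$ bad lifts of order $l$.

The current $f^l_*T_j$ is positive and closed, with mass
$A\int\omega\wedge(f^l)^*\omega^{k-1}\le C\delta^l$. Let $d\xi$ be the
Fubini--Study probability measure. Fubini's theorem and the Lelong--Jensen formula
\cite[III.5]{Dem} give
$$\int d\xi\int_{\Delta_\xi\setminus\Sigma_l}f^l_*T_j
=\int_{0<\|z\|<1}f^l_*T_j\wedge(\ddc\log\|z\|)^{k-1}\le C\delta^l .$$
By Fatou's lemma, $\int a_l\,d\xi\le C_0\delta^l$, where $C_0$ is independent of
$y$ and $r$. Fix $l_0$ with
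$$\epsilon^{-1}C_0\sum_{l>l_0}(\delta/\lambda)^l\le\tfrac12,
\qquad\text{and put}\qquad Y:=\Sigma_{l_0+1}.$$

\emph{A recursion.} Let $\chi$ be as in the statement, with $\chi=\kappa$ on the
$r_1$-neighbourhood of $Y$. The preimages of $y$ are not in $\Sigma_\infty$. So if
$y$ lies in this neighbourhood,
\begin{equation}\label{eq-rec1}
\tilde\cL^n1(y)\le\kappa d_kM_{n-1}=\lambda M_{n-1}.
\end{equation}

Suppose now $\dist(y,Y)\ge r_1$. The inverse branches of order at most $l_0$ are
defined on a ball of fixed radius around $y$. On it they have bounded derivatives
and stay at a positive distance from $\Sigma$. So we can fix $r$, independent of
$y$, such that there is no bad lift of order at most $l_0$.

Fix $\xi$. For each $x\in f^{-n}(y)$, either $x=\tau_n(0)$ for a good lift of order
$n$, or $f^{n-l}(x)=\tau_l(0)$ for a bad lift of some order $l\in(l_0,n]$. For the
points of the first kind we use \eqref{eq-small}. The points lying over a given bad
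lift of order $l$ contribute at most $M_{n-l}$, because $\chi\le1$ and $\phi\le0$.
Hence, for $|z|\le1/2$ with $\tau_0(z)\notin\Sigma_n$,
$$\tilde\cL^n1(y)\le e^{\eta n}\cL^n1(\tau_0(z))
+\epsilon^{-1}\sum_{l_0<l\le n}a_l(\xi)M_{n-l}.$$
Average over $\xi$ and over $1/4<|z|<1/2$. The distribution of $\tau_0(z)$ is
bounded by a constant times $\mu_0$, the constant depending on $r$. By Theorem
\ref{th-gap}, $\mu_0(\cL^n1)\le C\lambda^n$. We obtain
\begin{equation}\label{eq-rec2}
\tilde\cL^n1(y)\le C_1(\lambda e^\eta)^n
+\epsilon^{-1}C_0\sum_{l_0<l\le n}\delta^lM_{n-l},
\end{equation}
with $C_1\ge1$ independent of $n$ and $y$. Since $M_0=1$, the inequalities
\eqref{eq-rec1} and \eqref{eq-rec2} give $M_n\le2C_1(\lambda e^\eta)^n$ by
induction.
\endproof

\begin{proof}[End of the proof of Theorem \ref{th-var}]
\emph{The inequality.} By the ergodic decomposition of the entropy, we may assume
that $\nu$ is ergodic. Suppose first that $\nu(V)>0$ for an irreducible analytic
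set $V$ of dimension $q<k$. By (G) and Lemma \ref{le-mixed}, an
$(n,\epsilon)$-separated subset of $V\cap X_\infty$ has $O(n^q\delta^n)$ points. By
(K), $\Ent(\nu)\le\log\delta$, so $\Ent(\nu)+\nu(\phi)<\log\lambda$.

Suppose now that $\nu$ has no mass on proper analytic sets. Fix $\eta>0$ and take
$Y$ from Proposition \ref{pr-sup}. As $\nu(Y)=0$, we can choose $\chi$ with
$\nu(\log\chi)\ge-\eta$. Put $\tilde\phi:=\phi+\log\chi\le0$. Then
$f^j_*(e^{S_j\tilde\phi})\le\kappa^{-1}M_j$ almost everywhere.

Consider indices $n_1,\dots,n_k<n$ with minimum $j$. We can write
$\omega_{n_1}\wedge\dots\wedge\omega_{n_k}=(f^j)^*\sigma$, where $\sigma$ is an
absolutely continuous measure. By Lemma \ref{le-mixed}, its mass is at most
$C\delta^{n-j}$. Since $S_n\tilde\phi\le S_j\tilde\phi$, we get
$$\int e^{S_n\tilde\phi}\,\omega_{n_1}\wedge\dots\wedge\omega_{n_k}
\le CM_j\delta^{n-j}\le C(\lambda e^\eta)^n .$$

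Let $b<\Ent(\nu)$, and let $\epsilon$ be so small that (K) applies and $\tilde\phi$
varies by at most $\eta$ on balls of radius $\epsilon$. There is a set of positive
measure on which $S_n\tilde\phi\ge n(\nu(\tilde\phi)-\eta)$ for all $n\ge n_0$.
Apply (K) to this set, and (G) with $V=X$ to each of the separated points. The
corresponding sets in (G) are disjoint, so for large $n$,
$$c(\epsilon)\,e^{n(b+\nu(\tilde\phi)-2\eta)}
\le\int e^{S_n\tilde\phi}(\omega_0+\dots+\omega_{n-1})^k
\le Cn^k(\lambda e^\eta)^n .$$
Thus $\Ent(\nu)+\nu(\phi)\le\log\lambda+4\eta$, and we let $\eta\to0$.

\emph{Equality for $\mu_\phi$.} The conditional measures of $\mu_\phi$ on the
fibres of $f$ have weights $p:=e^\phi h/(\lambda\,h\circ f)$. A fibre has $d_k$
points, so $0\le-\mu_\phi(\log p)\le\log d_k$. The Rokhlin--Parry inequality
\cite{Parry} gives $\Ent(\mu_\phi)\ge-\mu_\phi(\log p)$. The function
$$\log h\circ f-\log h=\phi-\log\lambda-\log p$$
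is integrable. Its integral vanishes, as one sees by truncating $\log h$ and using
dominated convergence. Hence $\Ent(\mu_\phi)+\mu_\phi(\phi)\ge\log\lambda$.

\emph{Uniqueness.} Suppose that $\nu$ gives equality, and let $g$ be a smooth real
function. For small real $s$ the weight $\phi+sg$ is admissible, so
$$P(\phi+sg)\ge\Ent(\nu)+\nu(\phi+sg)=P(\phi)+s\,\nu(g).$$
By Theorem \ref{th-limit}, the derivative of the left-hand side at $s=0$ is
$\mu_\phi(g)$. Therefore $\nu(g)=\mu_\phi(g)$, and $\nu=\mu_\phi$.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{The bound on the oscillation}
Let $f[z_0:\dots:z_k]=[z_0^d:\dots:z_k^d]$ with $d\ge2$, so that $d_k/d_{k-1}=d$.
Each ergodic measure is carried by a real torus of some dimension $q$, on which the
non-zero coordinates have equal moduli. The entropy of such a measure is at most
$q\log d$, with equality for the Haar measure. Take a smooth weight with
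$-c\le\phi\le0$, equal to $-c$ on the torus of dimension $k$ and to $0$ on the
coordinate hyperplanes.

If $c=\log d$, the maximum of $\Ent(\nu)+\nu(\phi)$ is $(k-1)\log d$. It is
attained by the Haar measures of the torus of dimension $k$ and of the $k+1$ tori
of dimension $k-1$. So the strict inequality in \eqref{eq-osc} is needed in Theorem
\ref{th-var}.

If $0<c<\log d$, Theorem \ref{th-var} gives $\lambda=d^ke^{-c}$. The coordinate
hyperplanes are totally invariant, so $\cL_\phi^n1(y)\to d^{kn}$ as $y$ approaches
them. Hence $\|\lambda^{-n}\cL_\phi^n1\|_\infty=e^{cn}$. The space $\cB$ in Theorem
\ref{th-gap} therefore cannot be continuously embedded in $L^\infty$, even for
holomorphic maps.

\subsection{Skew products}
Let $f(x,y)=(R_1(x),R_2(x,y))$ on $\P^1\times\P^1$, where $R_1$ is a rational
function of degree $a\ge2$ and $R_2$ is a rational function of degree $b\ge2$ in
$y$. By \cite{DN}, $d_2=ab$ and $d_1=\max(a,b)$. All three theorems apply to
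H\"older weights of oscillation less than $\log\min(a,b)$, wherever the points of
indeterminacy of $R_2$ lie.

\subsection{Hopf manifolds}
In \cite[Section 4]{Vu} one finds endomorphisms of Hopf manifolds with
$d_k>d_{k-1}$. Theorems \ref{th-gap} and \ref{th-limit} apply to them, for all
H\"older weights satisfying \eqref{eq-osc}.

\end{document}
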